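# Every non-Sidon set is a set of analyticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kahane constructed non-Sidon sets satisfying very strong mesh conditions. In the dual of $(\mathbb Z/2\mathbb Z)^{\mathbb N}$ he showed that such a set can be chosen to be a set of analyticity. We prove that every non-Sidon subset of every discrete abelian group is a set of analyticity. This is Katznelson's dichotomy conjecture for discrete groups. We then strengthen Kahane's mesh theorems.

## 1. Background and results

Let $G$ be a compact abelian group with dual $\Gamma$. For $\Lambda\subset\Gamma$, let $A(\Lambda)$ be the algebra of restrictions to $\Lambda$ of Fourier transforms of $L^1(G)$, with the quotient norm. The set $\Lambda$ is *Sidon* if $A(\Lambda)=c_0(\Lambda)$.

A function $F$ on an open interval $I\ni0$ *operates* if $F\circ f\in A(\Lambda)$ for every $I$-valued $f\in A(\Lambda)$. The set $\Lambda$ is a *set of analyticity* if every operating function is analytic near $0$. A Sidon set is never a set of analyticity. The *dichotomy conjecture* says that all other sets are.

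A set is *quasi-independent* if it satisfies no nontrivial relation with coefficients in $\{-1,0,1\}$. A *$k$-mesh of height $h$* is a subset of $\{\sum_{j\le k}n_j\gamma_j:|n_j|\le h\}$, for some $\gamma_1,\dots,\gamma_k\in\Gamma$. Throughout, $w:[1,\infty)\to[1,\infty)$ is an arbitrary nondecreasing unbounded function.

### Previous results

Kahane [Ka] proved four theorems.

1. If $\Gamma$ has unbounded exponent, it contains a quasi-independent set which, for every $k$, has at least $\frac14k\log_2k$ points in some $k$-mesh of height 1.
2. The dual of $(\mathbb Z/p\mathbb Z)^{\mathbb N}$ contains a non-Sidon set with at most $kw(k)$ points in every $k$-mesh.
3. $\mathbb Z$ contains a non-Sidon set with at most $kw(kh)$ points in every $k$-mesh of height $h$.
4. For $p=2$, the set in his Theorem 2 can be chosen to be a set of analyticity.

Analyticity was known for $\Lambda=\Gamma$ infinite [HKKR], and for special classes such as sets containing arbitrarily large sumsets [V]. The dichotomy was verified almost surely in random models by Katznelson and Malliavin [KM] and by Kahane and Katznelson [KK]. Its analogue for homogeneous Banach algebras is false [Z]. Both [Ka] and [KK] record the conjecture as open. To my knowledge it has remained open in every infinite discrete abelian group.

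In Kahane's Theorem 1, the coin-weighing constructions of Lindström [L] and Cantor–Mills [CM] give $\frac12k\log_2k+O(k)$ points. The leading constant $\frac12$ is optimal.

### New results

For finite $E\subset\Gamma$, write $\|\cdot\|_E$ for the norm of $A(E)$. Put
$$\mathcal N_\Lambda(\rho)=\sup\{\|e^{if}\|_E:\ E\subset\Lambda\text{ finite},\ f:E\to\mathbb R,\ \|f\|_E\le\rho\}.$$
Trivially $\mathcal N_\Lambda(\rho)\le e^\rho$, and $\mathcal N_\Lambda$ is bounded if $\Lambda$ is Sidon.

**Theorem A (main theorem).** *Let $\Lambda$ be a non-Sidon subset of a discrete abelian group. Then $\Lambda$ is a set of analyticity. Moreover, with $c=2^{-40}\log2$,*
$$\mathcal N_\Lambda(\rho)\ge e^{c\rho}\qquad\text{for all }\rho>0.$$

The next theorem contains Kahane's Theorems 2, 3 and 4.

**Theorem B.** *Every infinite abelian group $\Gamma$ contains a set of analyticity $\Lambda$ with $|\Lambda\cap M|\le kw(kh)$ for every $k$-mesh $M$ of height $h$. If $\Gamma$ has bounded exponent, the bound can be taken to be $kw(k)$. Neither statement holds for a bounded $w$.*

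We also improve his Theorem 1. This is a short combination of Lindström's method with the recent disproof of Erdős's distinct subset sums conjecture.

**Theorem C.** *There is a function $\omega(k)\to\infty$ such that Kahane's Theorem 1 holds with $\frac12k\log_2k+k\,\omega(k)$ in place of $\frac14k\log_2k$.*

The dichotomy problem for Helson sets in non-discrete groups is not addressed here.

### Outline of the proof of Theorem A

Suppose exponentials have small norm on a finite set $E$. In §4 we construct a probability measure such that convolution with it contracts relative entropy by a factor $\kappa$, while its Fourier coefficients on $E$ are nearly $\sqrt\kappa$. In §6 we show that this is impossible when $E$ has no large quasi-independent subset. That step uses a dimension-free Gaussian comparison, proved in §5.

## 2. Preliminaries

Let $q(E)$ be the largest size of a quasi-independent subset of $E$. The only deep result used for Theorems A and B is the following.

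**Pisier's theorem [P].** *A set $\Lambda\subset\Gamma\setminus\{0\}$ is Sidon if and only if there is $\delta>0$ such that $q(E)\ge\delta|E|$ for every finite $E\subset\Lambda$.*

**Norms.** Write $\hat\mu(\gamma)=\int\gamma\,d\mu$. For finite $E$ put
$$X(g)=(\gamma(g))_{\gamma\in E}\in\mathbb C^E .$$
The norm $\|\cdot\|_E$ is dual to the supremum norm on polynomials with spectrum in $E$. It is a unital algebra norm, and its unit ball is the absolutely convex hull of $X(G)$.

We regard $\mathbb C^E$ as a real Euclidean space, with $\langle u,v\rangle=\operatorname{Re}\sum u_\gamma\bar v_\gamma$ and norm $|\cdot|$. The letter $Z$ denotes a standard Gaussian vector in the relevant real Euclidean space, independent of the variables already introduced.

**Entropy.** Let $D(\mu)\ge 0$ be the relative entropy of a probability measure $\mu$ with respect to Haar probability measure. For a random element $u$, let $D(u)$ be the relative entropy of its law. Put
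$$D(u\mid z)=\mathbb E\,D(\operatorname{law}(u\mid z))=D(u)+I(u;z),$$
where $I$ is mutual information. We use these standard facts.

- $D$ is convex, and is invariant under translations and continuous automorphisms.
- $D(u,z)=D(z)+D(u\mid z)$. Hence $D(u_1,\dots,u_m)\ge\sum_jD(u_j)$.
- For bounded measurable real $\phi$,
$$\int\phi\,d\mu\le D(\mu)+\log\int_G e^{\phi}.\tag{1}$$
- If $W$ is a vector-valued function of $g$, then $I(g;\sqrt s\,W+Z)\le\frac s2\mathbb E|W|^2$.

## 3. A finite piece of a non-Sidon set

Let $\Lambda$ be non-Sidon. To estimate $\mathcal N_\Lambda$, we may replace $\Lambda$ by $\Lambda\times\{1\}\subset\Gamma\times\mathbb Z$. This preserves supremum norms of polynomials, and therefore all the norms $\|\cdot\|_E$.

Fix an integer $\ell\ge16$ and put $L=\log(e\ell)$. Then $1\le L\le\ell/4$.

**Lemma 1.** *There are $n\ge1$ and $E\subset\Lambda$ such that $|E|=\ell n$, $q(E)\le n$, and $E$ is a union of at most $2\ell$ quasi-independent sets.*

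*Proof.* By Pisier's theorem there is a nonempty finite $E_0\subset\Lambda$ with $|E_0|\ge2\ell q(E_0)$. Take it minimal, and let $n=q(E_0)\ge1$.

Every nonempty proper subset $B$ of $E_0$ has $q(B)>|B|/(2\ell)$. So every subset of $E_0$ of size at least $\ell n$ contains a quasi-independent set of size at least $n/2$. Remove such sets successively until at least $\ell n$ elements have been removed. This takes at most $2\ell$ steps. Let $E$ consist of $\ell n$ of the removed elements. ∎

Fix this $E$ until the end of §6, and put $N=|E|=\ell n$. Replace $\Gamma$ by the group generated by $E$, so that $G$ is metrizable.

Because of the added coordinate, $X(G)$ is invariant under multiplication by unimodular scalars. This has two consequences:

- the unit ball of $\|\cdot\|_E$ is the convex hull of $X(G)$;
- if $z$ is Haar distributed and $\gamma\in E$, then $\gamma(z)$ is uniform on the unit circle.

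The next lemma is the usual entropy form of the Rudin–Chang inequality.

**Lemma 2.** *If $g$ has law $\mu$, then*
$$|\mathbb EX(g)|^2\le4\ell D(\mu).\tag{2}$$
*If moreover $W=PX(g)$, where $P$ is an orthogonal projection, then for $s>0$*
$$\mathbb E\big|\mathbb E[W\mid\sqrt s\,W+Z]\big|^2\le4\ell D(\mu)+2\ell sN.\tag{3}$$

*Proof.* Let $B$ be quasi-independent. Use $e^{tx}\le\cosh t+x\sinh t$ for $|x|\le1$ and integrate the resulting Riesz product. This gives
$$\int_G\exp\Big(\operatorname{Re}\sum_Ba_\gamma\gamma\Big)\le\prod_B\cosh|a_\gamma|\le \exp\Big(\tfrac12\sum_B|a_\gamma|^2\Big).$$
Taking $a_\gamma=\overline{\hat\mu(\gamma)}$ in (1) gives $\sum_B|\hat\mu(\gamma)|^2\le2D(\mu)$. Summing over the sets of Lemma 1 proves (2).

For (3), put $U=\sqrt s\,W+Z$ and apply (2) to the conditional law of $g$ given $U$. Then use $D(g\mid U)\le D(\mu)+sN/2$. ∎

Define the norm
$$\Phi(u)=\max_{g\in G}\langle u,X(g)\rangle .$$
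It satisfies $\Phi(u)\le\sum|u_\gamma|\le\sqrt N|u|$.

**Lemma 3.** *There is a probability measure $\lambda$ on $G$ with*
$$D(\lambda)\le nL,\qquad0\le\hat\lambda\le1,\qquad\sum_{\gamma\in E}(1-\hat\lambda(\gamma))\le2nL\le N/2.$$
*Moreover $\mathbb E\Phi(Z)\le5N\sqrt{L/\ell}$.*

*Proof.* We first count the subset sums of $E$. Give the elements of $E$ the weights $1,2,4,\dots$, and for each subset sum select the lightest subset having that sum.

Any set $B$ shattered by the selected family is quasi-independent. Otherwise there are distinct $B_1,B_2\subset B$ with equal sums and with $B_1$ lighter. A selected set with trace $B_2$ on $B$ could then be made lighter by replacing $B_2$ with $B_1$.

By the Sauer–Shelah lemma, $E$ therefore has at most $\sum_{j\le n}\binom Nj\le e^{nL}$ subset sums.

Now put
$$p=\prod_{\gamma\in E}\Big|\frac{1+\gamma}2\Big|^2=\prod_{\gamma\in E}\frac{1+\operatorname{Re}\gamma}2 .$$
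The coefficients of $\prod(1+\gamma)/2$ form a probability distribution on the subset sums. So $\hat p\ge0$, and $\int p\ge e^{-nL}$ by Parseval and Cauchy–Schwarz.

Let $\lambda$ have density $p/\int p$. This density is at most $e^{nL}$, so $D(\lambda)\le nL$. Since $1-t\le-\log t$,
$$\tfrac12\sum_E(1-\hat\lambda(\gamma))\le-\int\log p\,d\lambda=-D(\lambda)-\log\int p\le nL .$$

For the last assertion, let $\hat\lambda Z$ denote the coordinatewise product. By (1), for every $g$ and every $\beta>0$,
$$\langle\hat\lambda Z,X(g)\rangle=\int\langle Z,X(g+t)\rangle\,d\lambda(t)\le\frac1\beta\Big(nL+\log\int_Ge^{\beta\langle Z,X(t)\rangle}dt\Big).$$
Jensen's inequality gives $\mathbb E\Phi(\hat\lambda Z)\le nL/\beta+\beta N/2$. Optimizing $\beta$ gives the bound $N\sqrt{2L/\ell}$. Also
$$\mathbb E\Phi((1-\hat\lambda)Z)\le2\sqrt2\,nL\le2\sqrt2\,N\sqrt{L/\ell}.$$
Add the two bounds. ∎

## 4. Small exponentials give an entropy-contracting measure

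Call a probability measure $\nu$ on $G$ a *$(\kappa,\delta)$-measure* if

- (i) $\hat\nu(\gamma)=\delta>0$ for every $\gamma\in E$;
- (ii) $|\hat\nu(\chi)|^2\le\kappa$ for every $\chi\in\Gamma\setminus\{0\}$;
- (iii) $D(\nu*\mu)\le\kappa D(\mu)$ for every probability measure $\mu$.

**Proposition 4.** *Let $k,R$ be positive integers. Suppose that $\|e^{if}\|_E\le K$ for every real $f$ with $\|f\|_E\le k\sqrt R$. Then there is a $(\kappa,\delta)$-measure with*
$$\kappa=R^{-k},\qquad\delta\ge4^{-k}\sqrt\kappa/K.$$

*Proof.* Let $z=(z_{rj})_{r\le k,\,j\le R}$ be independent Haar elements of $G$. Define functions on $E$ by
$$f_r(\gamma)=R^{-1/2}\sum_{j=1}^R\operatorname{Re}\gamma(z_{rj}),\qquad v_z=\prod_{r=1}^k\sin f_r .$$
We have $\|f_r\|_E\le\sqrt R$. Expanding the sines into exponentials therefore gives $\|v_z\|_E\le K$.

So $v_z/K$ lies in the convex hull of $X(G)$, and there is a random element $y$ of $G$ with
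$$\mathbb E[X(y)\mid z]=v_z/K.$$
The conditional law of $y$ can be chosen measurably in $z$. This follows from Carathéodory's theorem and the existence of Borel sections for continuous surjections between compact metric spaces.

For $\xi\in\{1,\dots,R\}^k$ put $z_\xi=\sum_rz_{r\xi_r}$. Let $\nu$ be the average over $\xi$ of the laws of $y-z_\xi$.

*Property (i).* The rows of $z$ are independent, so $\hat\nu=a^k/K$ on $E$, where
$$a=\mathbb E\Big[e^{-i\theta_1}\sin\Big(R^{-1/2}\sum_j\cos\theta_j\Big)\Big]$$
and the $\theta_j$ are independent uniform angles. By symmetry,
$$a=\mathbb E\Big[\cos\theta\,\sin\frac{\cos\theta}{\sqrt R}\Big]\Big(\mathbb E\cos\frac{\cos\theta}{\sqrt R}\Big)^{R-1}\ge\frac5{12\sqrt R}\Big(1-\frac1{4R}\Big)^{R-1}\ge\frac1{4\sqrt R}.$$
Here we used $t\sin t\ge\frac56t^2$ for $|t|\le1$, and $\cos t\ge1-t^2/2$.

*Property (ii).* If $\chi\ne0$, the $R^k$ random variables $\chi(z_\xi)$ are orthonormal. Hence
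$$|\hat\nu(\chi)|\le\mathbb E\Big|R^{-k}\sum_\xi\chi(z_\xi)\Big|\le R^{-k/2}.$$

*Property (iii).* Let $t_1,\dots,t_R$ be independent Haar elements. Let $u$ be any random element of $G$, possibly depending on them. Superadditivity and invariance under automorphisms of $G^{R+1}$ give
$$\sum_jD(u-t_j)\le D(u,u-t_1,\dots,u-t_R)=D(u,t_1,\dots,t_R)=D(u\mid t_1,\dots,t_R).$$

Let $\mathcal F_r$ be the $\sigma$-algebra generated by the first $r$ rows of $z$. Applying this inequality conditionally on $\mathcal F_{r-1}$ gives, for every $u$,
$$\sum_jD(u-z_{rj}\mid\mathcal F_{r-1})\le D(u\mid\mathcal F_r).$$
Iterating for $r=k,k-1,\dots,1$ gives
$$\sum_\xi D(u-z_\xi)\le D(u\mid\mathcal F_k).$$

Take $u=y+g$, where $g$ has law $\mu$ and is independent of $(y,z)$. Then $D(u\mid\mathcal F_k)\le D(u\mid y,z)=D(\mu)$. By convexity,
$$D(\nu*\mu)\le R^{-k}\sum_\xi D(u-z_\xi)\le R^{-k}D(\mu).\qquad∎$$

The row-by-row argument is an entropy analogue of the potential method that Jaber, Kumar and Zuckerman use for linear hashing [JKZ].

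## 5. A dimension-free Gaussian comparison

Conditional means in a Gaussian channel also underlie the central limit theorems of Eldan, Mikulincer and Zhai [EMZ]. We need the following estimate, which we prove directly.

**Lemma 5.** *Let $W,W_1,\dots,W_m$ be bounded i.i.d. vectors in $\mathbb R^d$ with $\operatorname{Cov}W\preceq2I$. Let $\Phi(u)=\max_{t\in T}\langle u,t\rangle$, where $T$ is a compact subset of the centred ball of radius $b$. Put*
$$s=m^{-1/2},\qquad S=s\sum_j(W_j-\mathbb EW),\qquad V=\mathbb E\big|\mathbb E[W\mid\sqrt s\,W+Z]\big|^2 .$$
*Then*
$$\mathbb E\Phi(S)\le3\,\mathbb E\Phi(Z)+b\sqrt{2V}.$$

*Proof.* Centring $W$ can only decrease $V$, so assume $\mathbb EW=0$. Put $U=\sqrt s\,W+Z$ and
$$\psi(u)=\mathbb E[W\mid U=u]=\frac{\mathbb E\,We^{\sqrt s\langle u,W\rangle-s|W|^2/2}}{\mathbb E\,e^{\sqrt s\langle u,W\rangle-s|W|^2/2}} .$$
Differentiation gives $\nabla\psi(u)=\sqrt s\operatorname{Cov}(W\mid U=u)$. The matrix $B=\mathbb E\operatorname{Cov}(W\mid U)$ satisfies $0\preceq B\preceq2I$.

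*Step 1: replacing the summands by conditional means.* Take further independent standard Gaussian vectors $Z_1,\dots,Z_m$. Set
$$Z_j'=\sqrt s\,Z+\sqrt{1-s}\,Z_j,\qquad Z_j''=\sqrt{1-s}\,Z-\sqrt s\,Z_j,$$
$$U_j=\sqrt s\,W_j+Z_j',\qquad Y=S+Z.$$
For each fixed $j$, the vectors $Z_j'$ and $Z_j''$ are independent standard Gaussians, and
$$Y=\sqrt s\,U_j+\Big(\sqrt{1-s}\,Z_j''+s\sum_{i\ne j}W_i\Big).$$
The bracket is independent of $(W_j,U_j)$. Hence $\mathbb E[W_j\mid U_j,Y]=\psi(U_j)$. With $S'=s\sum_j\psi(U_j)$, it follows that
$$\mathbb E[S\mid Y]=\mathbb E[S'\mid Y].\tag{4}$$

*Step 2: $S'$ is close to $BZ$.* Given $Z$, the vectors $\psi(U_j)$ are i.i.d. Therefore
$$\mathbb E|S'-\mathbb E[S'\mid Z]|^2\le s^2mV=V.$$

Let $h(z)=\mathbb E\psi(\sqrt s\,W+z)$. Then $\mathbb Eh(Z)=0$ and $\mathbb E|h(Z)|^2\le V$. Write $h=\sum_{r\ge1}h_r$ for its decomposition by Hermite degree. Gaussian integration by parts gives
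$$h_1(z)=(\mathbb E\nabla h(Z))z=\sqrt s\,Bz.$$
The correlation between $Z_j'$ and $Z$ is $\sqrt s$. By Mehler's formula,
$$\mathbb E[S'\mid Z]=sm\,\mathbb E[h(Z_1')\mid Z]=\frac1s\sum_{r\ge1}s^{r/2}h_r(Z)=BZ+\sum_{r\ge2}s^{r/2-1}h_r(Z).$$
The last sum has mean square at most $V$, and it is orthogonal to $S'-\mathbb E[S'\mid Z]$. Thus
$$\mathbb E|S'-BZ|^2\le2V.\tag{5}$$

*Step 3: conclusion.* Choose $t(Y)\in T$ measurably with $\Phi(Y)=\langle Y,t(Y)\rangle$. By Jensen's inequality, (4) and (5),
$$\mathbb E\Phi(S)\le\mathbb E\Phi(Y)=\mathbb E\langle S'+Z,t(Y)\rangle\le\mathbb E\Phi((I+B)Z)+b\sqrt{2V}.$$
Since $(I+B)^2\preceq9I$, the vector $3Z$ has the law of $(I+B)Z$ plus an independent centred Gaussian vector. Jensen's inequality gives $\mathbb E\Phi((I+B)Z)\le3\,\mathbb E\Phi(Z)$. ∎

## 6. Entropy-contracting measures are small on $E$

Property (ii) gives $\delta^2\le\kappa$. The next proposition gains a power of $\ell$.

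**Proposition 6.** *If $\nu$ is a $(\kappa,\delta)$-measure with $\kappa=\ell^{-5}$, then*
$$\delta^2\le960\,\kappa L/\sqrt\ell.$$

*Proof.* Take $\lambda$ from Lemma 3, and put $\mu_1=\nu*\lambda$ and $\mu=\nu*\nu*\lambda$. By (iii),
$$D(\mu_1)\le\kappa nL,\qquad D(\mu)\le\kappa^2nL.$$

*Step 1: under $\mu$, the covariance of $X$ is bounded apart from a small part.* For a probability measure $\sigma$, put
$$\Sigma_\sigma=\int XX^*d\sigma=(\hat\sigma(\gamma-\gamma'))_{\gamma,\gamma'\in E}.$$
This is a positive semidefinite Hermitian matrix with unit diagonal. We have $\Sigma_\mu=\Sigma_{\mu_1}\circ\Sigma_\nu$, where $\circ$ is the entrywise product.

Let $Q$ be the spectral projection of $\Sigma_{\mu_1}$ for the eigenvalues greater than $\ell^3$. Its real rank is at most $2N/\ell^3$. Let $X=X(g)$ with $g\sim\mu_1$, and let $U=X/\ell+Z$. Conditional expectation minimizes mean square error, so (3) gives
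$$\begin{aligned}\mathbb E|QX|^2&\le\mathbb E|\mathbb E[X\mid U]|^2+\mathbb E|QX-\ell QU|^2\\&\le\Big(4\kappa LN+\frac{2N}\ell\Big)+\ell^2\cdot\frac{2N}{\ell^3}\le\frac{5N}\ell .\end{aligned}$$

Write $\Sigma_{\mu_1}=\Sigma'+\Sigma''$ with $\Sigma''=Q\Sigma_{\mu_1}$. Both parts are positive semidefinite, and
$$\operatorname{tr}\Sigma''\le5N/\ell,\qquad\|\Sigma'\|_{HS}^2\le\ell^3N.$$
Thus $\Sigma_\mu$ is the sum of three Hermitian matrices.

- The diagonal part of $\Sigma'\circ\Sigma_\nu$ is $\preceq I$.
- By (ii), its off-diagonal part has squared Hilbert–Schmidt norm at most $\kappa\ell^3N=N/\ell^2$. Its trace norm is therefore at most $N/\ell$.
- The matrix $\Sigma''\circ\Sigma_\nu$ is positive semidefinite by Schur's product theorem, and has trace at most $5N/\ell$.

Hence $\Sigma_\mu\preceq I+H$ for some $H\succeq0$ with $\operatorname{tr}H\le6N/\ell$.

Let $\Pi$ be the spectral projection of $\Sigma_\mu$ for the eigenvalues greater than 2. Then
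$$\operatorname{tr}\Pi\Sigma_\mu\le\operatorname{tr}\Pi+\operatorname{tr}H\le\tfrac12\operatorname{tr}\Pi\Sigma_\mu+6N/\ell.$$
Consequently, for $g\sim\mu$,
$$\mathbb E|\Pi X(g)|^2\le12N/\ell.\tag{6}$$
The remaining part $W=(I-\Pi)X(g)$ satisfies $\mathbb EWW^*\preceq2I$. So its real covariance is also $\preceq2I$.

*Step 2: sums of samples from $\mu$.* Put
$$m=\Big\lfloor\frac1{64\kappa^2L}\Big\rfloor,\qquad s=m^{-1/2}\le12\kappa\sqrt L .$$
Let $g_1,\dots,g_m$ be independent with law $\mu$. Set
$$\bar X=\mathbb EX(g_1)=\delta^2\hat\lambda|_E,\qquad S=s\sum_j(X(g_j)-\bar X).$$
By (3), the quantity $V$ of Lemma 5 for the vector $W$ satisfies
$$V\le4\kappa^2LN+2\ell sN\le N/\ell.$$
Apply Lemma 5 with $T=X(G)$ and Lemma 3 to $(I-\Pi)S$. Apply (6) and $\Phi\le\sqrt N|\cdot|$ to $\Pi S$. This gives
$$\mathbb E\Phi(S)\le15N\sqrt{L/\ell}+N\sqrt{2/\ell}+N\sqrt{12/\ell}\le20N\sqrt{L/\ell}.\tag{7}$$

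*Step 3: estimating an unknown translation.* Let $x$ be Haar distributed and independent of the $g_j$. Consider the observations $o=(x+g_1,\dots,x+g_m)$. Let $\tilde x$ be a measurable function of $o$ that maximizes
$$t\mapsto\sum_j\langle X(x+g_j),X(t)\rangle,$$
and put $u=\tilde x-x$.

The observations carry little information about $x$:
$$D(u)\le D(u\mid o)=D(x\mid o)=I(x;o)\le D(o\mid x)=mD(\mu).$$
By (2) and the choice of $m$,
$$|\mathbb EX(u)|^2\le4\ell m\kappa^2nL\le N/16.$$

On the other hand, $u$ maximizes
$$t\mapsto\frac1m\sum_j\langle X(g_j),X(t)\rangle=\langle\bar X+sS,X(t)\rangle.$$
Compare with $t=0$ and take expectations. Using Lemma 3, $|\bar X|\le\delta^2\sqrt N$ and (7), we get
$$\frac{\delta^2N}2\le\langle\bar X,X(0)\rangle\le\langle\bar X,\mathbb EX(u)\rangle+s\,\mathbb E\Phi(S)\le\frac{\delta^2N}4+\frac{240\,\kappa LN}{\sqrt\ell}.$$
Rearranging proves the proposition. ∎

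## 7. Proof of Theorem A

### Exponential growth

Let $k\ge9$, $\ell=2^{16k}$ and $R=2^{80}$. Then $R^{-k}=\ell^{-5}$ and $L\le13k$. Apply Propositions 4 and 6 with $K=\mathcal N_\Lambda(2^{40}k)$:
$$\frac{16^{-k}\kappa}{K^2}\le\delta^2\le960\cdot13k\cdot2^{-8k}\kappa .$$
Hence $K^2\ge16^k/(12480k)\ge4^k$. That is,
$$\mathcal N_\Lambda(2^{40}k)\ge2^k\qquad(k\ge9).$$
The function $\mathcal N_\Lambda$ is nondecreasing, and $\mathcal N_\Lambda(\rho)\ge\mathcal N_\Lambda(j\rho)^{1/j}$ for every integer $j\ge1$. Letting $j\to\infty$ gives $\mathcal N_\Lambda(\rho)\ge e^{c\rho}$.

### Analyticity

What remains is the classical argument of [HKKR], included for completeness. We return to the original group. Let $F$ operate in $A(\Lambda)$. Since $\Lambda$ is infinite, $F(0)=0$.

We use the following standard fact [R, Theorem 2.6.8]. For each finite subset of $\Gamma$ there is a finitely supported $\tau$, equal to 1 on that subset, with $\|\tau\|_{A(\Gamma)}\le2$.

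*Claim.* There are a finite $E_0\subset\Lambda$ and $\eta_0,K>0$ with the following property. If $f$ is real, finitely supported, zero on $E_0$, and $\|f\|_{A(\Lambda)}\le\eta_0$, then $\|F\circ f\|_{A(\Lambda)}\le K$.

Suppose not, and fix $\varepsilon>0$ with $[-\varepsilon,\varepsilon]\subset I$. Choose $f_j$ and $\tau_j$ inductively as follows.

- The function $f_j$ is real and finitely supported, and vanishes on the supports of $\tau_1,\dots,\tau_{j-1}$. It satisfies $\|f_j\|\le\varepsilon2^{-j}$ and $\|F\circ f_j\|\ge j$.
- The function $\tau_j$ is as above, and equals 1 on the supports of $f_1,\dots,f_j$.

Then $f=\sum f_j\in A(\Lambda)$ is $I$-valued, and $F\circ f_j=(\tau_j-\tau_{j-1})(F\circ f)$ for $j\ge2$. So $j\le4\|F\circ f\|$ for all $j\ge 2$, a contradiction. This proves the claim.

The set $\Lambda_0=\Lambda\setminus E_0$ is still non-Sidon. Let $E\subset\Lambda_0$ be finite and let $f$ be real on $E$. Take an extension of $f$ of nearly minimal norm, multiply it by a suitable $\tau$, take the real part, and delete the values on $E_0$. The resulting extension has norm at most $4(1+|E_0|)\|f\|_E$.

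By the claim, there is therefore $\eta>0$, independent of $E$, such that $\|F\circ f\|_E\le K$ whenever $f$ is real and $\|f\|_E\le\eta$.

Put $F_1(t)=F(\eta e^{-1}\sin t)$. Since $\|\sin(f+t)\|_E\le e^{\|f\|_E}$, we have
$$\|F_1(f+t)\|_E\le K\qquad(t\in\mathbb R,\ f\text{ real},\ \|f\|_E\le1).\tag{8}$$

We check that $F_1$ is continuous. The norms $\|1_B\|_E$, for finite $B\subset E\subset\Lambda_0$, are unbounded, because otherwise $\mathcal N_{\Lambda_0}$ would be bounded. Applying (8) to $f=h1_B$ and to $f=0$ gives
$$|F_1(t+h)-F_1(t)|\le\frac{2K}{\|1_B\|_E}\qquad\text{for }|h|\le\frac1{\|1_B\|_E}.$$
This proves continuity.

The Fourier coefficients $c_j$ of $F_1$ satisfy
$$c_je^{ijf}=\frac1{2\pi}\int_0^{2\pi}F_1(f+t)e^{-ijt}\,dt.$$
By (8),
$$|c_j|\le K/\mathcal N_{\Lambda_0}(|j|)\le Ke^{-c|j|}.$$
Thus $F_1$ is real-analytic, and $F(x)=F_1(\arcsin(ex/\eta))$ is analytic near $0$. ∎

## 8. Meshes

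We use the following selection principle, as Kahane does.

(∗) *If $\Gamma$ has unbounded exponent and $K_1,K_2,\dots$ are positive integers, there are $\beta_1,\beta_2,\ldots\in\Gamma$ satisfying no nontrivial finite relation $\sum n_i\beta_i=0$ with $|n_i|\le K_i$.*

Indeed, at step $i$ it suffices to choose $K_i!\,\beta_i$ outside a certain finite set, and the group $K_i!\,\Gamma$ is infinite.

### Proof of Theorem B

Put $w'=\max(1,w/2)$. For $j\ge1$ choose an integer $d_j\ge2$ with $w'(d_j)\ge2j$. By the Erdős–Sachs theorem [ES], there is a finite $2j$-regular graph $H_j$ with no cycle of length at most $d_j$. Take the $H_j$ disjoint and orient their edges.

For a nonempty finite set $B$ of edges, let $r(B)$ be the size of a largest forest in $B$. Then
$$|B|\le r(B)\,w'(r(B)).\tag{9}$$
To see this, consider the part $B_j$ of $B$ in $H_j$. If it is a forest, then $|B_j|=r(B_j)$. Otherwise $r(B_j)\ge d_j$. Since $B_j$ touches at most $2r(B_j)$ vertices, we then have $|B_j|\le2j\,r(B_j)\le r(B_j)w'(r(B))$. Summing over $j$ gives (9).

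Below we assign an element $\beta_v\in\Gamma$ to each vertex $v$, and set
$$\Lambda=\{\beta_u-\beta_v:(u,v)\text{ is an edge}\}.$$
In both cases distinct edges give distinct nonzero elements.

Each cycle gives a relation with coefficients $\pm1$. So a quasi-independent set of edges of $H_j$ is a forest, and contains less than a fraction $1/j$ of those edges. By Pisier's theorem $\Lambda$ is not Sidon. By Theorem A it is a set of analyticity.

*Bounded exponent.* Here $\Gamma$ contains an infinite $\mathbb F_p$-vector space for some prime $p$. Take the $\beta_v$ linearly independent in it. The edges of a forest then give linearly independent elements.

A $k$-mesh $M$ lies in an abelian group with $k$ generators, and every subgroup of that group can be generated by $k$ elements. So a forest in $\Lambda\cap M$ has at most $k$ edges. By (9), $|\Lambda\cap M|\le kw(k)$.

*Unbounded exponent.* Choose increasing integers $T_j\ge2$ such that $w(T_j)$ is at least twice the total number of edges of $H_1,\dots,H_j$. Choose the $\beta_v$ by (∗), with bound $2jT_j^{T_j}$ for the vertices of $H_j$.

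Let $M$ be a $k$-mesh of height $h$, and let $J$ be the least index with $T_J>kh$. The graphs $H_j$ with $j<J$ have at most $w(kh)/2$ edges in total.

Suppose that $M$ contains a forest of $k+1$ edges from the remaining graphs. By Cramer's rule, their coefficient vectors in $\{-h,\dots,h\}^k$ satisfy a nontrivial integer relation with coefficients at most $k!\,h^k\le T_J^{T_J}$ in modulus. The incidence vectors of a forest are linearly independent. So this gives a nontrivial relation among the $\beta_v$ of the kind excluded by (∗).

By (9), the remaining graphs therefore contribute at most $kw'(k)$ points. If $w(kh)\ge2$, the total is at most
$$w(kh)/2+kw(kh)/2\le kw(kh).$$
If $w(kh)<2$, the first contribution is zero and the total is at most $k$.

*Sharpness.* Suppose $|\Lambda\cap M|\le Ck$ for all $k$-meshes of height 1. A finite set $E\subset\Lambda\setminus\{0\}$ lies in the height-1 mesh generated by any maximal quasi-independent subset of $E$. Hence $|E|\le Cq(E)$, and $\Lambda$ is Sidon by Pisier's theorem. ∎

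### Proof of Theorem C

We use the disproof of Erdős's conjecture, due to GPT-6 Astra and reported in [AB, Appendix B, Theorem 1]:

*For every $\varepsilon>0$ there are arbitrarily large $n$ and $n$-element quasi-independent sets of positive integers with maximum at most $\varepsilon2^n$.*

Put $\phi(j)=q(\{1,\dots,2^j\})-j$. We have $\phi(0)=1$, and the map $T\mapsto\{1\}\cup\{2t:t\in T\}$ shows that $\phi$ is nondecreasing. The quoted theorem therefore gives $\phi(j)\to\infty$.

The construction follows Lindström [L]. Identify $0,\dots,k-1$ with the sets of positions of their nonzero binary digits. These sets form a family $\mathcal D$ closed under taking subsets. For $a\in\mathcal D$ and $f\in\mathbb Z^{\mathcal D}$, put
$$\Delta_af=\sum_{b\subset a}(-1)^{|b|}f(b).$$

Let $T_a$ be a largest quasi-independent subset of $\{1,\dots,2^{|a|}\}$. For each $t\in T_a$, choose $f_{a,t}:\mathcal D\to\{-1,0,1\}$ such that $f_{a,t}(b)$ depends only on $b\cap a$ and $\Delta_af_{a,t}=t$. If $a\not\subset a'$, then $\Delta_af_{a',t}=0$, because the terms cancel in pairs.

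The family $(f_{a,t})$ is quasi-independent. Given a nontrivial relation, take $a$ maximal among the sets occurring in it. Applying $\Delta_a$ would give a nontrivial relation in $T_a$.

We have thus found a quasi-independent subset of $\{-1,0,1\}^k$ of size
$$\sum_{a\in\mathcal D}|a|+\sum_{a\in\mathcal D}\phi(|a|).$$
Binary digit $i$ equals 1 for at least $k/2-2^i$ of the integers below $k$. So the first sum is at least $\frac12k\log_2k-O(k)$. For each fixed $j$, only $o(k)$ members of $\mathcal D$ have $|a|\le j$. So the second sum divided by $k$ tends to infinity.

Finally, use (∗) to choose a separate block of $k$ generators for each $k$, with coefficient bound $3^k$. Map the $k$-th set into the height-1 mesh of the $k$-th block. The union of the images is quasi-independent and has the required intersections. ∎
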